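\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{claim}[lem]{Claim}
\newtheorem{defi}[lem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\diam}{diam}

\title{Surface subgroups of one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether every one-ended hyperbolic group contains a surface subgroup. We prove that the answer is yes for virtually free-by-cyclic groups, where the free kernel may have infinite rank.

Together with known structure theorems, this settles the question for one-relator groups and for coherent cubulated hyperbolic groups.
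\end{abstract}

\maketitle

\section{Introduction}

\subsection{Surface subgroups.}
A \textbf{surface group} is the fundamental group of a closed surface of negative Euler characteristic. A well-known question of Gromov asks whether every one-ended hyperbolic group contains one \cite{Bes}.

This question lies behind much of the work on recognising free and surface groups. Jaikin-Zapirain and Morales \cite{JM25} recognise surface groups from their finite quotients among the groups with $\cd(G)=2$ and $b_2^{(2)}(G)=0$. Their approach to Mel'nikov's conjecture requires a finite-index subgroup with non-zero second cohomology, which a quasiconvex surface subgroup would provide.

By Kielak--Linton \cite{KL24}, a hyperbolic virtually special group in their class is virtually \textbf{free-by-cyclic}. This means that a finite-index subgroup has the form $L\rtimes\Z$, with $L$ free of finite or infinite rank. We answer Gromov's question for all such groups.

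\begin{thmA}\label{A}
Let $G$ be a hyperbolic group that is virtually free-by-cyclic. Then either $G$ is virtually free or $G$ contains a surface subgroup.
\end{thmA}

Positive answers are known for closed hyperbolic $3$-manifolds \cite{KM12}, for random groups \cite{CW15a} and for random graphs of free groups \cite{CWi}. They are also known for certain mapping tori of free group endomorphisms \cite{CW15b}.

The closest result is due to Wilton \cite{Wil18}. Following Calegari \cite{Cal08} and Kim--Oum \cite{KO14}, he treated graphs of free groups with \emph{cyclic} edge groups. The proof of Theorem \ref{A} comes down to graphs of free groups with edge groups of higher rank, where no genericity is available. For these, Wilton \cite{Wil24} found one-ended subgroups of infinite index. We use both of his theorems.

\subsection{One-relator groups.}
A group is \textbf{$2$-free} if its two-generator subgroups are free.

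\begin{thmA}\label{B}
Let $G$ be a finitely generated one-relator group that is not virtually free.
\begin{enumerate}
\item If $G$ has torsion or is $2$-free, then $G$ contains a surface subgroup.
\item In general, $G$ contains a surface subgroup or a Baumslag--Solitar subgroup. In particular, every one-ended hyperbolic one-relator group contains a surface subgroup.
\end{enumerate}
\end{thmA}

Part (2) relies on the recent preprints \cite{OAIa,OAIb}. Theorem \ref{A} and part (1) do not.

A $2$-free one-relator group is locally quasiconvex \cite{Lin25b} and virtually special, so its surface subgroups are virtual retracts \cite{HW08}. Unless it is free, it therefore has a finite-index subgroup with positive second Betti number. This supplies the extra hypothesis in \cite[Theorem D]{JM25}.

\subsection{Coherent groups.}
The next result has no restriction on dimension in its second case.

\begin{thmA}\label{C}
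Let $G$ be a hyperbolic, virtually compact special group that is not virtually free. Assume that either
\begin{enumerate}
\item $\cd_\Q(G)=2$ and $b_2^{(2)}(G)=0$; or
\item $G$ is coherent (for instance, locally quasiconvex).
\end{enumerate}
Then $G$ contains a surface subgroup.
\end{thmA}

Part (2) uses the preprint \cite{FLS26}. We do not settle Gromov's question for all cubulated hyperbolic groups, because Section \ref{sinks} needs the kernel $L$ to be free.

\subsection{More details on our methods.}
We construct a non-free subgroup of $G$ that is a graph of free groups with cyclic edge groups, and then apply \cite{Wil18}. Its vertex groups are free subgroups of $G$ that we call \emph{pieces}. A piece has boundary curves of two kinds, \emph{inputs} and \emph{outputs}. Any output can be glued to any input of the same \emph{type}, and the result embeds in $G$. So the problem is to balance inputs against outputs.

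\textbf{Sinks.} For each type we build pieces with many inputs of that type and arbitrarily little output. One-endedness gives a locally finite mod $2$ chain bounding the inputs. We cut it off far out in the cyclic direction, where its boundary is negligible. What remains lies in a free group, and there linear programming turns it into an injective surface.

\textbf{Standard outputs.} The outputs of a sink are few, but they are arbitrary curves. We cut the sink open and add standard material, at a cost linear in its output, so that all outputs come from one finite list. Balancing is then a perturbation of a diagonal linear system.

Several ideas are borrowed. The linear programs are variants of Calegari's \cite{Cal09}. Solving gluing equations with an invariant measure is in the spirit of Agol \cite{Ago13}, and correcting an approximate solution is in the spirit of Kahn--Markovic \cite{KM15}. The unfolding in Section \ref{split} follows \cite{DF05,Tou15}, and the removal of sparse walls is modelled on \cite{Wil24}. The ports of Section \ref{pieces} are a case of the combination in \cite{MM10}.

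\section{Preliminaries}

\subsection{Results that we quote}

\begin{thm}[Wilton \cite{Wil18,Wil24}]\label{wilton}
Let $G$ be a torsion-free one-ended hyperbolic group.
\begin{enumerate}
\item If $G$ is a finite graph of finitely generated free groups with cyclic edge groups, then $G$ contains a surface subgroup.
\item $G$ contains a surface subgroup or a one-ended quasiconvex subgroup that does not split over $\Z$.
\item If $G$ is cubulated and is not a surface group, then it has a one-ended quasiconvex subgroup of infinite index.
\end{enumerate}
\end{thm}

\begin{thm}[Linton \cite{Lin26}]\label{linton}
If $L$ is free and $L\rtimes_\psi\Z$ is finitely generated, then $L=K*\big(\mathop{\ast}_{i\in\Z}\psi^i(C)\big)$ for some finitely generated subgroups $K$ and $C$.
\end{thm}

\begin{thm}[Wise \cite{Wis00}]\label{omni}
Let $w_1,\dots,w_s$ be non-trivial elements of a free group, no two of which have conjugate non-trivial powers. There is $k\geq1$ such that, for all $e_1,\dots,e_s\geq 1$, some finite quotient gives each $w_i$ order $ke_i$.
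\end{thm}

\begin{thm}[Bowditch \cite{Bow98}, Mackay \cite{Mac10}]\label{annuli}
Let $G$ be a torsion-free one-ended hyperbolic group that does not split over $\Z$, and give $\partial G$ a visual metric. There is $\kappa\geq1$ such that any two points of an annulus $\{\rho\leq d(x,\cdot)\leq2\rho\}$ are joined by an arc in $\{\rho/\kappa\leq d(x,\cdot)\leq2\kappa\rho\}$.
\end{thm}

We also use the theorems of M.~Hall and Howson on subgroups of free groups.

\subsection{Gluing equations}
Consider finitely many blocks, each with finitely many ends. Every end has a label, and the labels carry a fixed-point-free involution $\sigma\mapsto\bar\sigma$. Non-negative weights on the blocks satisfy the \textbf{gluing equations} if, for every $\sigma$, the ends labelled $\sigma$ and $\bar\sigma$ have the same total weight.

An integral solution allows us to take copies of the blocks and pair off all their ends. The equations have integer coefficients. So a non-zero solution yields a non-zero integral one, and the linear programs below attain their optima at rational points.

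\begin{lem}\label{periodic}
Let $F$ be a finitely generated free group. Let $\Omega\subset(\F_2^k)^F$ be defined by finitely many $F$-orbits of affine equations, each in finitely many coordinates. If $\Omega\neq\emptyset$, then some point of $\Omega$ has a finite orbit.
\end{lem}

\begin{proof}
The set $\Omega$ is a coset of a compact group, and its Haar measure is $F$-invariant. Choose a ball in $F$ that contains the support of one equation from each orbit.

As blocks, take the patterns on this ball that occur in $\Omega$. Give each block an end for every generator and inverse generator, labelled by the pattern on the overlap with the neighbouring ball. The probabilities of the patterns satisfy the gluing equations. An integral solution is a labelled finite cover of the rose, and hence gives a periodic point of $\Omega$.
\end{proof}

\subsection{Extremal surfaces in graphs}
For a compact surface $S$, let $\chi^-(S)$ be the sum of $\max(0,-\chi)$ over its components.

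Let $S$ map to a finite graph $R$, with each boundary circle an immersed loop. Make the map transverse to the midpoints of the edges. Compress along the closed curves in their preimage, discard closed components, and replace the regions that map to vertices by discs.

The result is a \textbf{fatgraph}: a union of \textbf{strips} over the edges of $R$ and \textbf{polygons} over its vertices. It has the same boundary as $S$, and $\chi^-$ has not increased. A $\pi_1$-injective surface without closed components is already homotopic to a fatgraph.

\begin{lem}\label{modtwo}
Let $S_0\to R$ be a compact surface, possibly non-orientable, with no null-homotopic boundary circle. There are a finite cover $R'\to R$, of degree $n$, and a surface $S\to R'$ such that:
\begin{itemize}
\item $\partial S\to R'$ is the pull-back of $\partial S_0\to R$;
\item every component of $S$ is $\pi_1$-injective;
\item $\chi^-(S)\leq n\chi^-(S_0)$.
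\end{itemize}
\end{lem}

\begin{proof}
Assume that $\partial S_0$ is immersed. A fatgraph over $R'$ with the required boundary is the same as a choice, over each edge of $R'$, of a perfect matching of the boundary edges lying over it. Take as blocks the stars of the vertices of $R$, with a matching chosen over each half-edge. The number of polygons over a vertex depends only on its block. So $-\chi(S)/n$ is a linear function on a polytope of solutions to the gluing equations. This polytope is non-empty, and the minimum is attained by some $S\to R'$.

Suppose that a component of $S$ is not $\pi_1$-injective. Then the pull-back of $S$ to the universal cover of $R'$ contains an essential simple closed curve. By residual finiteness, this curve embeds in the pull-back of $S$ to a finite cover $R''$, and it is null-homotopic in $R''$. Compress along it and discard any closed component. Such a component is not a sphere, so $\chi$ strictly increases. Passing to a fatgraph contradicts minimality.
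\end{proof}

Now let $Y\to R$ be an immersion of finite graphs, and let
\[
\zeta\in H_2(R,Y;\Q)=\ker\big(H_1(Y;\Q)\to H_1(R;\Q)\big).
\]
Define $\|\zeta\|$ to be the infimum of $\chi^-(S)/n$ over the oriented surfaces $(S,\partial S)\to(R,Y)$ that represent a positive multiple $n\zeta$.

A component of $S$ is \textbf{essential} if it is $\pi_1$-injective and distinct boundary lines of its universal cover lie in distinct elevations of $Y$. In that case the stabiliser in $\pi_1S$ of such an elevation is exactly the corresponding boundary subgroup.

\begin{lem}\label{extremal}
The infimum $\|\zeta\|$ is attained by a surface all of whose components are essential.
\end{lem}

\begin{proof}
Any surface can be replaced by a fatgraph without changing its class or increasing $\chi^-$. If both sides of a strip lie over the same edge of $Y$, cut across the strip. This shortens the boundary and does not increase $\chi^-$. So we may assume that each side of a polygon is labelled by an ordered pair of distinct edges of $Y$. There are then no monogons, because $Y\to R$ is an immersion.

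If a label occurs twice in a polygon, split the polygon in two. This increases $\chi$. So only finitely many polygons are needed, and $\|\zeta\|$ is the value of a rational linear program. Hence it is attained.

Discard closed components, discs and inessential annuli, which represent zero. Suppose that a remaining component is not essential. Then it contains an essential loop that is null-homotopic in $R$, or an essential arc that is homotopic into $Y$. By Scott \cite{Sco78}, the loop or arc lifts to an embedded one in a finite cover of $S$. Compressing along it decreases $\chi^-/n$, a contradiction.
\end{proof}

\section{A good splitting}\label{split}

\begin{pro}\label{reduce}
It is enough to prove Theorem \ref{A} for one-ended hyperbolic groups $G=L\rtimes\Z$, with $L$ free, that do not split over $\Z$ and satisfy:
\begin{itemize}
\item[$(*)$] no non-trivial finitely generated subgroup of $L$ is normalised by an element of $G\smallsetminus L$.
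\end{itemize}
\end{pro}

\begin{proof}
Every non-free subgroup of $L\rtimes\Z$ is again free-by-cyclic, and $(*)$ passes to subgroups. We may assume that $G=L\rtimes\Z$, and we pass to a one-ended free factor.

If $(*)$ fails, choose $F\leq L$ and $s\notin L$ violating it, with $\rk F$ minimal. Then $s$ acts on $F$ as an atoroidal, fully irreducible automorphism. The group $G'=F\rtimes\langle s\rangle$ is hyperbolic \cite{Bri00} and cubulated \cite{HaW15}. By Theorem \ref{wilton}(3), it has a one-ended quasiconvex subgroup $G''$ of infinite index.

Finitely generated subgroups of infinite index in $F$ are quasiconvex in $G'$ \cite{Mit99}. So the non-trivial ones have finite index in their normalisers. Since $G''$ has infinite index in $G'$, it follows that $G''$ satisfies $(*)$. Now apply Theorem \ref{wilton}(2).
\end{proof}

From now on $G$ is as in Proposition \ref{reduce}, and $\phi\colon G\to\Z$ is the map with kernel $L$. We may pass to finite-index subgroups, since this preserves $(*)$ and the conclusion of Theorem \ref{annuli}.

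Suppose that $G$ acts on a tree with finitely generated free stabilisers. A \textbf{cut} at a vertex $v$ is a non-empty proper clopen subset of $\partial G_v$. It is \textbf{visible} on an incident edge $e$ if both it and its complement meet $\partial G_e$.

\begin{pro}\label{tree}
After passing to a finite-index subgroup, $G$ acts cocompactly on a tree $T$ with the following properties.
\begin{itemize}
\item[(T1)] The vertex and edge stabilisers are non-trivial finitely generated subgroups of $L$. Each vertex has a level $\ell(v)\in\Z$, adjacent levels differ by one, and $\ell(gv)=\ell(v)+\phi(g)$.
\item[(T2)] Stabilisers of distinct edges intersect trivially.
\item[(T3)] For each $v$ there is a finite graph $R_v^+$ with fundamental group $G_v$ and a distinguished subgraph. This subgraph carries the stabilisers of the edges going down from $v$, and it carries no non-trivial element fixing an edge going up from $v$. There is also a graph $R_v^-$ with up and down exchanged.
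\item[(T4)] Every cut is visible on at least two edges.
\end{itemize}
\end{pro}

\begin{proof}
For a finite family of non-trivial finitely generated free groups, let $c$ be the sum of the numbers $2\rk-1$.

\begin{claim}
Properties (T1)--(T3) can be achieved.
\end{claim}

\begin{proof}
Use the notation of Theorem \ref{linton} and put $C_i=\psi^i(C)$. Choose $n$ so that $A=K*C_{-n}*\dots*C_n$ contains $\psi(K)$, and let $B=A*C_{n+1}$. The subgroup $C_{-n}*\psi(A)$ is a free factor of $L$ that lies in $B$ and has the same rank, so it equals $B$.

Put $A_j=\psi^j(A)$. The amalgam of $\psi^a(B),\dots,\psi^b(B)$ along the $A_j$ is $A_a*C_{a+n+1}*\dots*C_{b+n+1}$, which embeds in $L$. Hence $G$ is the HNN extension of $B$ along $A_0\cong A_1$.

Let $\mathcal A_j$ be the set of $L$-conjugacy classes of non-trivial intersections $A_0^{g_0}\cap\dots\cap A_j^{g_j}$ with $g_i\in L$. This is a free factor system, and $\mathcal A_{j+1}$ refines both $\mathcal A_j$ and $\psi(\mathcal A_j)$. A proper refinement decreases $c$. So $\mathcal A_j=\psi(\mathcal A_j)$ for large $j$, and then $\mathcal A_j$ is empty by $(*)$.

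An element of $A_0\cap A_j^g$ fixes edges at all intermediate levels of the Bass--Serre tree. So these intersections are trivial for large $j$. The subgroup $\phi^{-1}(j\Z)$ is then an HNN extension of a free group along two free factors, $A_0$ and $A_j$, which form a malnormal family. Rename this subgroup $G$ and rescale $\phi$. Its Bass--Serre tree satisfies (T1)--(T3).
\end{proof}

Among the minimal $G$-trees satisfying (T1)--(T3), choose $T$ to minimise $c$ of the edge groups of $G\backslash T$.

\begin{claim}
The tree $T$ satisfies (T4).
\end{claim}

\begin{proof}
Dunwoody \cite{Dun82} proved that a connected graph with more than one end has an infinite and co-infinite set of vertices, with finite coboundary, that is nested with all its images under automorphisms. We apply this to a Cayley graph of $G_v$ in which some of the cosets corresponding to incident edges have been coned off.

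If a cut at $v$ is visible on no edge, cone off all these cosets. We obtain a free splitting of $G_v$ relative to its edge groups. This is impossible, because $G$ is one-ended.

If a cut is visible only on $e$, cone off all the cosets except that of $e$. We obtain a cut $U$, visible only on $e$, that is nested with its $G_e$-translates. Let $g\in G_v\smallsetminus G_e$. Intersect the side of $U$ that misses $\partial G_{ge}$ with the side of $gU$ that misses $\partial G_e$. The result is visible on no edge, so it is empty. Thus $U$ is nested with all its $G_v$-translates.

These translates are the edges of a $G_v$-tree $S$ with trivial edge stabilisers. The minimal subtree $S_e$ of $G_e$ has edge set $G_eU$. The stabilisers of incident edges outside $G_ve$ are elliptic in $S$.

Equivariantly replace $v$ by $S$, and replace $e$ by the cone on $S_e$ with apex at the other end of $e$. Each edge of $S$ lies in exactly one triangle, so we can collapse the triangles through these edges. This leaves a tree $T'$ in which $e$ has been replaced by one edge for each vertex of $S_e$.

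Pass to the minimal subtree of $T'$. Its edge stabilisers are non-trivial, since $G$ is one-ended. The natural map to $T$ gives (T1) and (T3). Property (T2) holds because distinct vertex stabilisers of $S_e$ intersect trivially. Finally, $G_e$ has been replaced by the vertex groups of a free splitting, so $c$ has decreased. This is a contradiction.
\end{proof}

This proves the proposition.
\end{proof}

By (T2) the action on $T$ is acylindrical, so the vertex and edge groups are quasiconvex \cite{Kap01}. Hence $G$ is virtually compact special \cite{Wis21}, and its quasiconvex subgroups are separable \cite{HW08}.

Fix a tree of spaces $\widetilde X\to T$. This is a contractible $2$-complex with a free cocompact $G$-action. It has a tree over each vertex of $T$, and the product of a tree with an interval over each edge. The trees over the midpoints of edges are the \textbf{walls}, and we assume that they are subcomplexes. Each wall bounds two half-spaces, which are uniformly quasiconvex.

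\begin{pro}\label{sparse}
Let $e$ be an edge of $T$, let $u$ be an endpoint of $e$, and let $M$ have finite index in $G_e$. There is a finite-index subgroup $G_0\leq G$ with $G_0\cap G_e=M$ and the following property. The $G_0$-stabiliser $D$ of the component of $T\smallsetminus G_0e$ containing $u$ is one-ended.
\end{pro}

\begin{proof}
We first treat a single wall.

\begin{claim}\label{half}
The limit set of a half-space is connected.
\end{claim}

\begin{proof}
Let $f$ be a non-constant locally constant function on this limit set. The sets $\partial G_v$, for $v$ in the half-tree, have dense union, and those of adjacent vertices meet. Their diameters tend to zero. So $f$ is non-constant on a non-empty finite collection of them.

Join two of the corresponding vertices when $f$ is non-constant on the limit set of the edge between them. By (T4), every vertex of this finite forest has valence at least two, except that the vertex next to the wall may have valence one. No such forest exists.
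\end{proof}

Given $r$, separability of $M$ provides a finite-index subgroup $G_0$ with $G_0\cap G_e=M$ such that distinct $G_0$-translates of the wall of $e$ are at least $r$ apart. Let $Z\subset\widetilde X$ be the complementary region on which $D$ acts. Let $W_i$ be the walls bounding $Z$, and let $\Lambda_i$ be the limit set of the half-space beyond $W_i$. Then
\[
\partial G=\partial Z\cup\bigcup_i\Lambda_i,\qquad \partial Z\cap\Lambda_i=\partial W_i,\qquad \diam\Lambda_i\to0.
\]
These half-spaces are uniformly quasiconvex and at least $r$ apart. So, for $r$ large, the usual comparison of distances with Gromov products gives
\[
d(\Lambda_i,\Lambda_j)>4\kappa^2\min(\diam\Lambda_i,\diam\Lambda_j)\qquad(i\neq j).
\]

Suppose that $f$ is a non-constant locally constant function on $\partial Z$. Call $i$ \emph{exceptional} if $f$ is non-constant on $\partial W_i$. There are finitely many exceptional indices, and $f$ extends by constants over the other sets $\Lambda_i$. There is at least one exceptional index, because $\partial G$ is connected.

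Choose an exceptional $\Lambda_i$ of least diameter $d$, and let $x\in\Lambda_i$. Apply Theorem \ref{annuli} with $\rho=2\kappa d$. The arcs that it provides miss every exceptional set, so $f$ is constant on the annulus $\{\rho\leq d(x,\cdot)\leq2\rho\}$. Redefine $f$ to take this constant value outside the annulus.

We get a non-constant locally constant function on the limit set of the half-space of $W_i$ that contains $Z$. This contradicts Claim \ref{half}. Hence $\partial Z=\partial D$ is connected.
\end{proof}

\section{Pieces}\label{pieces}

Fix the graphs $R_v^\pm$ of (T3) equivariantly and call them \textbf{charts}. Let $R$ be a chart at $v$ and let $e$ be an oriented edge with origin $v$. Write $Y_e\to R$ for the core graph of $G_e$.

The elevations of the graphs $Y_e$ to the universal cover of $R$ are the \textbf{edge trees}. They correspond to the edges of $T$ at $v$. By (T2), there is an integer $\delta\geq1$ that bounds the diameter of the intersection of any two distinct edge trees, in every chart.

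Let $\Theta\to R$ be an immersion of a finite connected graph. A \textbf{slot} over $e$ is a component of $\Theta\times_RY_e$. Its fundamental group is the intersection of $\pi_1\Theta$ with an edge stabiliser. A \textbf{bond} joins a slot over $e$ to a slot over $\bar e$, and identifies their fundamental groups by a conjugation in $G_e$.

An \textbf{immersed graph of groups} $P$ consists of finitely many graphs $\Theta$ and some bonds, with no slot used twice. Attaching a cylinder for each bond gives a $2$-complex $|P|$. The fundamental group of each component of $|P|$ embeds in $G$, and its Bass--Serre tree embeds in $T$ \cite{Bas93}.

A \textbf{type} is a finite connected graph $\lambda$ with $\pi_1\lambda\cong\Z$, together with an immersion into some $Y_e$. The chart is part of the data. Let $N(\lambda)$ be the $\delta$-neighbourhood of $\lambda$ in the corresponding cover of $Y_e$.

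For each type, use Hall's theorem to fix a finite cover $\widehat Y_\lambda\to Y_e$ in which $N(\lambda)$ embeds. We call it the \textbf{port} of $\lambda$. Write $M_\lambda=\pi_1\widehat Y_\lambda$, and let $w_\lambda\in M_\lambda$ be the circle of $\lambda$.

\begin{defi}
A \textbf{piece} is an immersed graph of groups $P$ with the following extra data.
\begin{itemize}
\item Some unbonded slots are \textbf{outputs}. An output comes with a covering map onto a type, compatible with the immersions into $Y_e$.
\item Some other unbonded slots are \textbf{input slots}. An input slot over $\bar e$ comes with a type $\lambda$ over $e$ and a conjugation, in $G_e$, of its fundamental group onto a subgroup $H\leq M_\lambda$. Some closed elevations of $w_\lambda$ to the $H$-cover of the port are its \textbf{inputs}.
\end{itemize}
We require that every component of $|P|$ has free fundamental group, and that the circles of all the inputs and outputs sum to zero in $H_1(|P|;\F_2)$.
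\end{defi}

The \textbf{exponent} of an input or output is its degree over its type. The \textbf{balance} $b(P)$ is the vector, indexed by types, whose $\lambda$-coordinate is the total exponent of the outputs of type $\lambda$ minus that of the inputs of type $\lambda$. A cover of degree $n$ of a piece is a piece, with balance $nb(P)$.

\begin{pro}\label{close}
Suppose that a positive rational combination of the balances of finitely many pieces is zero, and that one of these pieces has an output. Then $G$ contains a surface subgroup.
\end{pro}

\begin{proof}
In a connected piece, no two inputs or outputs have conjugate non-trivial powers. For different slots this follows from (T2). For the same slot it holds because $w_\lambda$ is embedded in the port.

By Theorem \ref{omni}, we can pass to covers in which all inputs and outputs have the same exponent. After taking suitable numbers of copies, we can match the outputs with the inputs, type by type. Glue along the matched circles.

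This gives a graph of free groups $\Delta$ with cyclic edge groups. By Mayer--Vietoris, $H_2(\Delta;\F_2)\neq0$. So some component of $\Delta$ has non-free fundamental group.

\begin{claim}
The fundamental group of each component of $\Delta$ embeds in $G$.
\end{claim}

\begin{proof}
Let $\Theta$ be a vertex graph, and view $\widetilde\Theta$ as a subtree of the universal cover of its chart. For each edge tree $Y$ that belongs to an output, add to $\widetilde\Theta$ the $\delta$-neighbourhood $N_Y$ of $Y\cap\widetilde\Theta$ in $Y$. Call the resulting tree $\widetilde\Theta^+$.

Three pairwise intersecting subtrees have a common point. Hence, for each such $Y$ and every other edge tree $Y'$ meeting $\widetilde\Theta$,
\begin{equation}\label{helly}
Y\cap Y'\subset N_Y.
\end{equation}
In particular $\widetilde\Theta^+\cap Y=N_Y$.

Now take an input slot with group $H\leq M_\lambda$. Let $Z_H$ be the subgraph of the $H$-cover of the port formed by the core and the elevations of $N(\lambda)$ around the inputs. These elevations are pairwise disjoint, and each is isomorphic to the thickened output matched with it. Glue the graphs $Z_H$ to the graphs $\Theta^+$ along them.

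The universal cover of a component of the union is a tree $V$ made of copies of the trees $\widetilde\Theta^+$ and $\widetilde Z_H$. We check that $V$ maps to the chart by an immersion. A vertex of $V$ lies in at most one copy of a tree $\widetilde\Theta^+$. An edge of $\widetilde Z_H\subset Y$ that leaves $N_Y$ does not lie in $\widetilde\Theta^+$. By \eqref{helly}, it also lies in no other edge tree that meets $\widetilde\Theta$. So no two edges of $V$ fold.

For the same reason, an edge tree belonging to a bond or to an input slot of $\Theta$ meets $V$ only inside $\widetilde\Theta^+$. The edge tree containing $\widetilde Z_H$ meets $V$ exactly in $\widetilde Z_H$.

Thus the old bonds and input slots remain distinct slots with the same groups, and each $Z_H$ is a new slot with group $H$. Bond $Z_H$ to its input slot. We obtain an immersed graph of groups with the same fundamental groups as $\Delta$.
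\end{proof}

So $G$ contains a non-free graph of free groups with cyclic edge groups. This subgroup contains no Baumslag--Solitar group, so it is hyperbolic \cite{BF92}. It has a one-ended free factor, which splits in the same way, and Theorem \ref{wilton}(1) applies.
\end{proof}

\section{Sinks}\label{sinks}

A vertex graph $\Theta$ of a piece is an \textbf{end graph} if it has no input slots and one of the following holds:
\begin{itemize}
\item it lies over $R_v^+$, its bonds go down and its outputs go up;
\item it lies over $R_v^-$, its bonds go up and its outputs go down.
\end{itemize}
The \textbf{necks} of an end graph are its edges that do not lie over the distinguished subgraph of the chart. By (T3), bonds avoid the necks, and the circle of every output crosses a neck.

A \textbf{sink} of type $\lambda$ is a piece with the following properties. It has inputs, all of type $\lambda$. All its outputs lie on designated end graphs. Every neck of these graphs is crossed by the circle of an output. Each output is regarded as its own type.

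\begin{pro}\label{sink}
For every type $\lambda$ and every $\varepsilon>0$, there is a sink of type $\lambda$ whose number of necks is at most $\varepsilon$ times the total exponent of its inputs. There is also a piece that has outputs but no inputs.
\end{pro}

\begin{proof}
Let $\lambda$ lie over the oriented edge $e$. Apply Proposition \ref{sparse} to $M_\lambda$ and the terminus of $e$, and let $D$ be the resulting one-ended group.

Let $X$ be the compact graph of spaces for $D$, with an annulus attached by one of its boundary circles along $w_\lambda$. Since $D$ is not free, $\phi(D)\neq0$. So $D\cap L$ defines an infinite cyclic cover of $X$, whose vertex spaces have levels.

Let $X_i$ be the part of this cover between the walls at levels $\pm(i+\frac12)$, and let $\partial X_i$ be the union of these walls. Each component of $X_i$ is aspherical, and its fundamental group is a finitely generated subgroup of $L$. So $X_i$ is homotopy equivalent to a finite graph.

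Fix a large integer $m$. Let $I$ be the union of the free boundary circles of the annuli at levels in $[-m,m]$. The number of cells of $X_{2m}$ is at most a constant multiple of the number of circles of $I$, with a constant independent of $m$.

\begin{claim}\label{first}
There are a finite cover $X'$ of a component of $X_{2m}$ and an oriented surface
\[
(S_1,\partial S_1)\longrightarrow(X',\partial X'\cup I'),
\]
where $I'$ is the preimage of $I$, with the following properties. The boundary circles in $I'$ map homeomorphically to distinct circles, of total exponent $d\geq1$. Moreover $\chi^-(S_1)\leq cd$, where $c$ is independent of $m$.
\end{claim}

\begin{proof}
The universal cover of $X$ is one-ended, so its first compactly supported cohomology with $\F_2$ coefficients vanishes. By duality, every locally finite mod $2$ one-cycle in it bounds a locally finite $2$-chain. Apply this to the preimage of $I$.

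Choose a component of $X_{2m}$ whose number of cells is at most a fixed multiple of its number of circles of $I$. Restrict the chain to its universal cover. The restriction bounds the preimage of $I$, modulo the preimage of $\partial X_{2m}$. These conditions form an affine system as in Lemma \ref{periodic}. So there is such a chain in a finite cover of the component.

Pair the sides of its $2$-cells over each edge, leaving one side free over each edge of its boundary. We get a compact surface $S_0$, possibly non-orientable. Its boundary runs once around each circle over $I$. Its other boundary circles are closed trails in the walls, so they are not null-homotopic. Each $2$-cell is used at most once, so $\chi^-(S_0)$ is at most a fixed multiple of the total exponent of the circles over $I$.

Apply Lemma \ref{modtwo} and choose a component that satisfies the same bound and has a boundary circle over $I$. It is $\pi_1$-injective. Distinct boundary lines over $I$ in its universal cover map to distinct elevations of $I$, because each elevation is covered only once.

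Let $S_1$ be this component or its orientation double cover. In the cover corresponding to $\pi_1S_1$, its boundary circles over $I$ are distinct closed elevations of $I$. By Hall's theorem this remains true in some finite cover $X'$.
\end{proof}

For $m\leq i\leq2m$, let $X_i'$ be the preimage of $X_i$ in $X'$. By excision, $[S_1]$ defines classes
\[
\zeta_i\in H_2(X_i',\partial X_i'\cup I';\Q).
\]
Represent each of these pairs by an immersion of finite graphs, and put $a_i=\|\zeta_i\|$. Since $a_m\geq0$ and $a_{2m}\leq cd$, there is $i$ with
\[
m<i\leq2m\qquad\text{and}\qquad a_i-a_{i-1}\leq cd/m.
\]
Let $S$ be an essential surface that represents $n\zeta_i$ and attains $a_i$, as given by Lemma \ref{extremal}.

The fundamental groups of the components of $S$ are subgroups of $L$. By Howson's theorem, their actions on $T$ define an immersed graph of groups. Use the charts $R^+_v$ at level $i$ and $R^-_v$ at level $-i$, and designate the graphs at these levels as end graphs.

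Since $S$ is essential, its boundary circles in $\partial X_i'$ lie in distinct slots and generate their fundamental groups. These slots are the outputs. The boundary circles in $I'$ are distinct elevations of $w_\lambda$. They lie in unbonded slots, because the edges in $De$ do not belong to the tree of $D$. These circles are the inputs, and their total exponent is at least $nd$.

The surface $S$ gives the required relation in homology. Finally, delete every neck that is not crossed by the circle of an output. This preserves the relation and replaces the fundamental groups by free factors. We obtain a sink of type $\lambda$.

\begin{claim}
This sink has at most $3\delta c\,nd/m$ necks.
\end{claim}

\begin{proof}
Cut $S$ along the preimage of $\partial X'_{i-1}$, which we may assume consists of essential curves. The inner part represents $n\zeta_{i-1}$. So the outer part $\Sigma$ satisfies
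\[
\chi^-(\Sigma)\leq n(a_i-a_{i-1})\leq c\,nd/m.
\]
The surface $\Sigma$ is $\pi_1$-injective, so we can regard it as a fatgraph over the charts, with immersed boundary. Outside annular components, its strips are joined through bigons into at most $3\chi^-(\Sigma)$ maximal chains.

Each neck is the image of a strip. By (T3), both sides of this strip lie on outputs. They lift to two distinct boundary lines, since an immersed line in a tree crosses each edge at most once. As $S$ is essential, these lines lie in distinct edge trees. So the chain containing the strip is not annular and has at most $\delta$ strips.
\end{proof}

Taking $m$ large proves the first statement.

For the second, choose a vertex space of $X'$ that contains a boundary circle of $S_1$ over $I$. Restrict $[S_1]$ to this vertex space, relative to all its slots with non-trivial fundamental group. The inputs in any one slot are disjoint embedded circles in a cover of the port, so they are independent in homology. Hence the restricted class is non-zero.

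Lemma \ref{extremal} represents a multiple of it by an essential surface. The components of this surface form a piece with no bonds and no inputs, whose outputs are the boundary circles.
\end{proof}

\section{Standard outputs}

We write $\|\cdot\|$ for the $\ell^1$-norm of a vector indexed by types, and $\mathbf e_\lambda$ for the basis vectors.

\begin{pro}\label{standard}
Let $\cS$ be a non-empty set of sinks. There are a constant $C$ and a piece $Q$ with the following properties. Let $\Lambda$ be the finite set of types of the inputs and outputs of $Q$.
\begin{enumerate}
\item Every input of $Q$ has the type of some sink in $\cS$.
\item Let $P\in\cS$ have type $\lambda$, total input exponent $d$ and $n$ necks. Then there are a piece $P'$ and an integer $N\geq1$ such that
\[
b(P')/N=-d\,\mathbf e_\lambda+E,
\]
where $E$ is supported on $\Lambda$ and $\|E\|\leq Cn$.
\end{enumerate}
\end{pro}

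\begin{proof}
\textbf{Tiles.} Cut every neck of a sink $P$ at its midpoint. The components of $|P|$ that result are \textbf{tiles}. Bonds and input slots lie inside tiles.

In each output, mark the edges on its circle and orient the other edges towards the circle. The \textbf{state} of a half-neck records two things. The first is the half-edge of the chart that it lies over. The second concerns the edges of the graphs $Y_e$ over this edge of the chart, which we call \textbf{strands}. For each strand, the state says whether the corresponding edge of the fibre product lies in an output, and if so how it is marked or oriented. The two halves of a neck have opposite states $\sigma$ and $\bar\sigma$.

The cuts divide the outputs into finite trees, called \textbf{corners}, whose cut ends are their \textbf{feet}. Every corner has a foot. By (T3), a corner embeds in the finite forest obtained by cutting $Y_e$. Its \textbf{shape} is its image in this forest, together with the markings, the orientations and the states at its feet. There are finitely many shapes.

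A \textbf{model} is a finite connected graph obtained by gluing shapes along feet with the same strand and opposite states. Each vertex of a model either lies on two marked edges and has no outgoing edge, or lies on no marked edge and has exactly one outgoing edge. So a model has as many edges as vertices, and it contains exactly one circle. A model with marked edges is therefore a type, whose circle is the marked one.

Take finitely many tiles from sinks, and pair off all their half-necks so that paired states are opposite. The result is a piece, for the following reasons.
\begin{itemize}
\item The new vertex graphs are immersed, and the bonds and input slots are unchanged.
\item The corners assemble into slots that are models. Those with marked edges are the outputs.
\item Each fundamental group is a free product of tile groups and a free group, so it is free.
\item No $2$-cell meets a neck. So the mod $2$ chains that witness the relations in the original sinks are sums of chains in the tiles, and these add up to a witness in the new complex.
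\end{itemize}

\textbf{The standard tiles.} The \textbf{germ} of a half-neck consists of its state and, for each of its strands in an output, the shape and foot of the corner that ends there. Let $\gamma(\tau)$ be the vector that counts the germs in a tile $\tau$.

There are finitely many germs. So we can choose finitely many sinks in $\cS$ whose tiles span the same rational vector space of germ counts as the tiles of all sinks in $\cS$. Passing to finite covers multiplies germ counts by positive integers. We may therefore assume that the end graphs of the chosen sinks have girth greater than twice the size of any shape.

Let $\cF$ be the collection of all tiles of the chosen sinks. Every shape that occurs in $\cS$ occurs in $\cF$.

Given a finite set of models, a \textbf{decoration} of a tile assigns to each corner a corner of the same shape in one of the models. The \textbf{decorated state} of a half-neck is its state together with the feet assigned to its strands. Its opposite is obtained by replacing each foot by the one glued to it in its model. If decorated tiles are glued along opposite decorated states, then every output covers one of the models.

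\begin{claim}\label{markov}
There are a finite set of models and, for each shape $s$ that occurs in $\cF$, a corner $p(s)$ of shape $s$ in one of them, with the following property. Call the decoration given by $p$ the \emph{default} decoration. The gluing equations for decorated tiles of $\cF$ have a rational solution that gives positive weight to every default-decorated tile.
\end{claim}

\begin{proof}
Let $n(\sigma)$ be the number of half-necks of state $\sigma$ in $\cF$. Since $\cF$ consists of all the tiles of some sinks, $n(\sigma)=n(\bar\sigma)$.

A \emph{patch} is a finite tree of copies of tiles of $\cF$, glued along opposite states. Its weight $\mu$ is the product of the numbers $1/n(\sigma)$ over its glued necks. This is the probability of seeing the patch if one starts from any one of its tiles and attaches to each half-neck a uniformly chosen half-neck of the opposite state.

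By the girth condition, a corner has at most one foot on each half-neck. Also, two corners with feet on the same two half-necks share the path between them. Follow two different corners of one tile through a patch. The necks that they share then lie in the intersection of two distinct edge trees, so they are within distance $\delta$ of one another.

A \emph{labelled model} is a model whose corners are labelled by corners of tiles of $\cF$ with the same shapes. The \emph{window} $W(p)$ of a corner $p$ is the labelled ball about $p$, of radius $\delta+2$ necks, in the universal cover of its model. It determines a patch, and hence has a weight $\mu(W(p))>0$.

Regard all possible windows as blocks. Give each an end at every foot of its central corner, labelled by the largest ball about that foot which the window contains. The probabilistic description of $\mu$ shows that it is a positive rational solution of these gluing equations. Integral solutions are realised by labelled models. In particular, every window occurs in a labelled model.

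Now we define the defaults. For each state $\sigma$, fix a half-neck $h(\sigma)$ of $\cF$ with state $\bar\sigma$. For a corner $c$ of $\cF$, let $W_0(c)$ be the window obtained by always attaching $h(\sigma)$ to a half-neck of state $\sigma$. Apart from its central label, $W_0(c)$ depends only on the shape $s$ of $c$.

For each $s$, choose a labelled model with a corner $p(s)$ that has such a window. After passing to a finite cover, the window is embedded. Changing the label of $p(s)$ then gives labelled models that realise $W_0(c)$ for every $c$ of shape $s$. They all have the same underlying model.

Subtract from $\mu$ a small rational multiple of the window counts of these labelled models. What remains is still a positive rational solution, so it is realised by further labelled models with rational weights. Altogether we get finitely many labelled models, with positive rational weights $\nu$, such that
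\begin{equation}\label{windows}
\sum_{p\,:\,W(p)=W}\nu(p)=\mu(W)\qquad\text{for every window }W.
\end{equation}
Here $\nu(p)$ is the weight of the labelled model containing $p$.

Let $\tau\in\cF$. For each corner $c$ of $\tau$, choose a corner $p_c$ labelled $c$ in one of these labelled models. Call the choice \emph{compatible} if the patches $W(p_c)$ agree wherever they overlap, so that their union $U$ is a patch. Give a compatible choice the weight
\[
\mu(U)\prod_c\frac{\nu(p_c)}{\mu(W(p_c))}.
\]

Fix a half-neck of $\tau$ and the choices $p_1,\dots,p_k$ for the corners with a foot on it. Sum over the choices for the other corners. By \eqref{windows} and the probabilistic description of $\mu$, the total weight is
\[
\mu\Big(\bigcup_{i=1}^kW(p_i)\Big)\prod_{i=1}^k\frac{\nu(p_i)}{\mu(W(p_i))}
=\prod_{i=1}^k\nu(p_i)\,\prod_xn(\sigma_x)^{j(x)-1}.
\]
In the last product, $x$ runs over the glued necks of the union, $\sigma_x$ is the state of $x$, and $j(x)$ is the number of windows $W(p_i)$ that cross $x$.

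Only necks with $j(x)\geq2$ contribute, and these lie within distance $\delta$ of the given neck. So the product is unchanged if each $p_i$ is replaced by its neighbour across the given neck. The compatibility of $p_1,\dots,p_k$ is unchanged for the same reason, and so are the weights $\nu(p_i)$. Thus the gluing equations hold.

Now forget the labels. We get a solution for decorated tiles. The windows $W_0(c)$ of the corners of one tile are compatible, so every default-decorated tile has positive weight.
\end{proof}

Let $Q$ be a piece obtained from an integral multiple of this solution. It satisfies (1).

Now let $P\in\cS$ have $n$ necks, and give its tiles the default decoration. For a default-decorated tile, the decorated state of a half-neck depends only on its germ. So the error in the gluing equations for a weighted collection of such tiles is a linear function of its germ count.

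The germ count of $P$ has norm $2n$. By the choice of $\cF$, it equals $\sum_{\tau\in\cF}a_\tau\gamma(\tau)$ for rational numbers with $|a_\tau|\leq C_1n$, where $C_1$ is independent of $P$. Form the sum of:
\begin{itemize}
\item the default-decorated tiles of $P$, each with weight $1$;
\item the default-decorated tiles $\tau\in\cF$, with weights $-a_\tau$;
\item $C_2n$ times the solution of Claim \ref{markov}.
\end{itemize}
This satisfies the gluing equations. For a suitable integer $C_2$, independent of $P$, all its weights are non-negative. Multiply by a common denominator $N$ and glue, to obtain a piece $P'$.

The piece $P'$ consists of $N$ copies of each tile of $P$ and $O(Nn)$ tiles of $\cF$, so it has $O(Nn)$ necks. Every output covers a model that occurs in $Q$, and an output of exponent $k$ crosses necks at least $k$ times. The number of strands at a neck is bounded, so the outputs have total exponent $O(Nn)$. The inputs in the tiles of $\cF$ have types in $\Lambda$ and total exponent $O(Nn)$. The remaining inputs are $N$ copies of those of $P$. This proves (2).
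\end{proof}

\section{The proof of Theorem \ref{A}}

Let $G$ be as in Section \ref{split}. Call a type $\lambda$ \textbf{producible} if some positive rational combination of balances of pieces has all coordinates non-negative and has positive $\lambda$-coordinate. By the second part of Proposition \ref{sink}, producible types exist.

Let $\cS$ be the set of all sinks of producible type. Let $C$, $Q$ and $\Lambda$ be given by Proposition \ref{standard}. Some sink in $\cS$ occurs in $Q$, so $\Lambda\neq\emptyset$.

The inputs of $Q$ have producible types. Add to $b(Q)$ large multiples of combinations that produce them. We obtain a positive rational combination $g$ of balances that is non-negative and is positive on $\Lambda$. Let $\Lambda'\supset\Lambda$ be its finite support. Every type in $\Lambda'$ is producible.

Fix $\varepsilon>0$. For each $\lambda\in\Lambda'$, Proposition \ref{sink} gives a sink of type $\lambda$ with at most $\varepsilon$ necks per unit of input. This sink belongs to $\cS$. By Proposition \ref{standard}, there is a piece $P_\lambda$ whose balance is a positive rational multiple of
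\[
-\mathbf e_\lambda+E_\lambda,\qquad\text{where $E_\lambda$ is supported on $\Lambda$ and $\|E_\lambda\|\leq C\varepsilon$.}
\]
Neither $C$ nor $g$ depends on $\varepsilon$. So, for small $\varepsilon$, the linear system
\[
\sum_{\lambda\in\Lambda'}x_\lambda(\mathbf e_\lambda-E_\lambda)=g
\]
has a unique solution. This solution is rational and close to $g$, so every $x_\lambda$ is positive.

Hence a positive rational combination of balances of pieces is zero. One of these pieces has an output, because $g\neq0$. By Proposition \ref{close}, $G$ contains a surface subgroup. \qed

\section{The proofs of Theorems \ref{B} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{C}]
In case (1), $G$ is virtually free-by-cyclic by \cite{KL24}, and Theorem \ref{A} applies.

In case (2), a torsion-free finite-index subgroup of $G$ has a quasiconvex hierarchy that ends in trivial groups \cite{Wis21}. Choose a non-free group $H$ in the hierarchy whose vertex groups are free. Then $H$ is hyperbolic, virtually special and coherent, and $\cd(H)=2$.

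Fisher, Linton and S\'anchez-Peralta \cite{FLS26} prove that a finitely generated, coherent, virtually RFRS group of cohomological dimension two is virtually free-by-cyclic. Virtually special groups are virtually RFRS, so this applies to $H$. Now apply Theorem \ref{A} to $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
One-relator groups have rational cohomological dimension at most two and vanishing second $L^2$-Betti number \cite{DL07}. By Theorem \ref{C}(1), it is enough to know that $G$ is hyperbolic and virtually compact special.

If $G$ has torsion, this is due to Wise \cite{Wis21}. If $G$ is $2$-free, it is due to Louder--Wilton \cite{LW22} and Linton \cite{Lin25a}. This proves (1).

By \cite{OAIa}, a finitely generated one-relator group with no Baumslag--Solitar subgroup is hyperbolic. By \cite{OAIb}, a hyperbolic one-relator group is virtually compact special. This proves (2).
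\end{proof}

\end{document}
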